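\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theoreme}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\En}{\mathcal E}
\newcommand{\Den}{\mathcal D}
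\newcommand{\Rap}{\mathrm{RapDec}}

\begin{document}

\title[Endpoint local smoothing of FIO]{Endpoint local smoothing for Fourier integral operators satisfying cinematic curvature conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local smoothing estimate with no loss of regularity for Fourier integral operators with cinematic curvature in $2+1$ dimensions, for every $4<p<\infty$. Both the order and the range of $p$ are optimal. In particular, the endpoint conjecture of Heo, Nazarov and Seeger holds in the plane and on every compact Riemannian surface. In $n+1$ dimensions, $n\geq3$, we obtain the endpoint estimate for $p>2(n+1)/(n-1)$; this threshold cannot be lowered when $n$ is odd. The new ingredients are a power saving for tangencies between two families of curves, and a pruning of wave packets which passes from one scale to the next at a summable cost in $L^2$.
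\end{abstract}
\maketitle

\section{Introduction}

We study the $L^p$ regularity, at the critical order, of Fourier integral operators whose canonical relation has cinematic curvature. The model is the half-wave propagator $e^{it\sqrt{-\Delta}}$ on $\R^n$. Sogge \cite{Sogge} conjectured that for $p\geq 2n/(n-1)$ integration in time gains almost $1/p$ derivatives over the fixed time estimate. Heo, Nazarov and Seeger \cite{HNS} conjectured that for $p>2n/(n-1)$ the gain is exactly $1/p$. Our subject is this endpoint question, with variable coefficients.

Let $Z$ and $Y$ be paracompact manifolds of dimensions $n+1$ and $n$, where $n\geq2$, and let $\mathscr C$ be a homogeneous canonical relation from $T^*Y\setminus0$ to $T^*Z\setminus0$. Denote by $\varPi_{T^*Y}$ and $\varPi_Z$ the projections of $\mathscr C$ to $T^*Y\setminus 0$ and to $Z$. Following \cite{MSS}, we say that $\mathscr C$ satisfies the \emph{cinematic curvature condition} if
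\[
\operatorname{rank} d\varPi_{T^*Y}\equiv 2n,\qquad \operatorname{rank} d\varPi_Z\equiv n+1,
\]
and if, for each $z$, the conic hypersurface obtained by projecting $\varPi_Z^{-1}(z)$ to $T_z^*Z$ has $n-1$ nonzero principal curvatures at every point. For $\mathscr F\in I^{\sigma-\frac14}(Z,Y;\mathscr C)$ we consider the inequality
\begin{equation}\label{eq:main}
\|\mathscr Ff\|_{L^p_{\rm loc}(Z)}\leq C\|f\|_{L^p_{\rm comp}(Y)}.
\end{equation}
Put
\[
\sigma(p)=\frac{n-1}2-\frac np,\qquad p_2=4,\qquad p_n=\frac{2(n+1)}{n-1}\quad(n\geq3).
\]

For $n=2$, Gao, Miao and Yang \cite{GMY} proved \eqref{eq:main} for $\sigma<0$ when $2<p\leq3$, for $\sigma<\frac3{4p}-\frac14$ when $3<p\leq4$, and for $\sigma<\frac5{4p}-\frac38$ when $4<p<6$. After the solution of the Euclidean problem by Guth, Wang and Zhang \cite{GWZ}, Gao, Liu, Miao and Xi \cite{GLMX} reached $\sigma<-\max\{0,\sigma(p)\}$ for all $2\leq p<\infty$. For $n\geq3$, Beltran, Hickman and Sogge \cite{BHS} proved \eqref{eq:main} for $p\geq p_n$ and $\sigma<-\sigma(p)$. Larger ranges of $p$ are known when the curvatures have one sign \cite{GHLW,Wang}. For the Euclidean propagator, a recent preprint \cite{OAI} proves Sogge's conjecture in every dimension, with logarithmic weights at the critical order; see also the account and the extension in \cite{LL}.

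The estimates just listed all have a loss. The order $\sigma=-\sigma(p)$ was attained for $n\geq4$ and $p>2(n-1)/(n-3)$, in \cite{HNS} for the Euclidean propagator and by Lee and Seeger \cite{LS} for Fourier integral operators. To our knowledge it has not been attained for any finite $p>2$ when $n=2$ or $n=3$, even with constant coefficients. The problem is recorded as open in \cite{GHLW}.

\begin{theoreme}\label{theo1}
Let $n\geq2$ and $\mathscr F\in I^{\sigma-\frac14}(Z,Y;\mathscr C)$, where $\mathscr C$ satisfies the cinematic curvature condition. Then \eqref{eq:main} holds whenever
\[
p_n<p<\infty\qquad\text{and}\qquad \sigma\leq-\sigma(p).
\]
In particular, for $n=2$ it holds for $4<p<\infty$ and $\sigma=\frac2p-\frac12$.
\end{theoreme}

\begin{remark}
A focusing wave shows that $\sigma\leq-\sigma(p)$ is necessary for $e^{it\sqrt{-\Delta}}$. Besicovitch sets show that $\sigma=0$ is impossible when $p>2$; see \cite{Wolff99}. For $n=2$ and $2<p<\infty$, Theorem \ref{theo1} and \cite{GLMX} therefore give a complete answer: \eqref{eq:main} holds for the whole class if and only if
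\[
2<p\leq4,\ \ \sigma<0,\qquad\text{or}\qquad 4<p<\infty,\ \ \sigma\leq\tfrac2p-\tfrac12.
\]
For odd $n$ the threshold $p_n$ cannot be lowered, by \cite[Proposition 1.3]{BHS}. For $n\geq3$ we make no claim about $p\leq p_n$, where the endpoint problem for the wave equation remains.
\end{remark}

We record two consequences. The solution of
\begin{equation}\label{eq:cauchy}
(\partial_t^2-\Delta_{\rm g})u=0,\qquad u(\cdot,0)=u_0,\qquad \partial_tu(\cdot,0)=u_1
\end{equation}
on a compact Riemannian manifold without boundary is given by operators of the above class, with $\sigma=0$ and $\sigma=-1$; see \cite{MSS}.

\begin{corollary}
Let $u$ solve \eqref{eq:cauchy} on such a manifold $M$ of dimension $n\geq2$, and let $I$ be a compact interval. Then
\[
\|u\|_{L^p(M\times I)}\leq C\bigl(\|u_0\|_{L^p_{\sigma(p)}(M)}+\|u_1\|_{L^p_{\sigma(p)-1}(M)}\bigr),\qquad p_n<p<\infty.
\]
By finite speed of propagation, the same holds for $M=\R^n$.
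\end{corollary}

Next let $Af(x,t)$ be a smoothly localized average of $f$ over plane curves $\varSigma_{x,t}$ which satisfy the rotational and cinematic curvature conditions of \cite{Sogge}. Then $A$ belongs to our class with $n=2$ and $\sigma=-1/2$.

\begin{corollary}
For $4<p<\infty$ we have $\|Af\|_{L^p_{2/p}(\R^{2+1})}\leq C\|f\|_{L^p(\R^2)}$.
\end{corollary}

Let us describe the proof for $n=2$. By duality, one has to bound the set where a sum of waves, issued from the points of a set $E$, exceeds $\alpha$ times the typical height of a single wave. As in \cite{HNS}, we split the sum into a part with small support and a part with a good $L^2$ bound. A cube of side $D$ with many more than $D$ points of $E$ contributes to the first part. For $n\geq4$ the dispersive estimate then makes the remaining waves almost orthogonal. For $n=2$ it misses by a power of $D$.

Instead we use the fact that two wave packets interact only if their fronts are tangent. We show that two separated families of about $D$ fronts are tangent along only a fraction $D^{-c}$ of their packets. These packets can be discarded, and the others are orthogonal up to negligible errors. The cost is summable over all scales above a fixed power of $\alpha$. At that initial scale we use the wave envelope estimate of \cite{GWZ}. It loses $\alpha^\e$, and this loss is absorbed because $p>4$.

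The argument is arranged as follows. Section \ref{sec2} reduces Theorem \ref{theo1} to a single frequency and sets up the wave packets. Section \ref{sec3} proves the tangency estimate. It combines a three-curve count, as in Kolasa and Wolff \cite{KW}, with the high-low method of Guth, Solomon and Wang \cite{GSW} and with decoupling, used as in Pramanik and Seeger \cite{PS}. Related incidence estimates appear in \cite{Wolff00,Gal,Xie}. Section \ref{sec4} treats the initial scale by means of the wave packet density introduced in \cite{GHLW}. Section \ref{sec5} contains the iteration. Rapidly increasing scales also occur in Tao's $\e$-removal lemma for restriction estimates \cite{Tao}. The Appendix sums the frequencies by the method of Pramanik, Rogers and Seeger \cite{PRS}.

\subsection*{Notations}
We put $d=n-1$, and $q_n$ is the exponent conjugate to $p_n$. The relation $X\lesssim X'$ means $X\leq CX'$, and $X\approx X'$ means $X\lesssim X'\lesssim X$. Constants may depend on the operator, on the exponents and on the parameters $\e,\delta,N$, but never on a scale, a generation or the set $E$. By $\Rap(D)$ we mean a quantity which is $O_N(D^{-N})$ for every $N$. The Fourier transform is $\widehat f(\eta)=\int e^{-iy\cdot\eta}f(y)\dif y$. We write $\eta=(\eta',\eta_n)$ and $\omega=\eta'/\eta_n\in\R^d$.

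\section{Preliminaries and Reductions}\label{sec2}

\subsection{Normalization of the phase function}
In suitable coordinates, and up to a smoothing operator, $\mathscr F$ is locally a finite sum of operators
\[
f\mapsto\int e^{i\phi(z,\eta)}b(z,\eta)\widehat f(\eta)\dif\eta,\qquad \phi(z,\eta)=\eta_nh(z,\omega),
\]
where $b$ is a symbol of order $-\sigma(p)$; see \cite{MSS,BHS}. Let $Z_0=B(0,\e_0)\subset\R^{n+1}$ and $\Xi=[-\e_0,\e_0]^d$, with $\e_0$ small. We may suppose that $b$ is supported where $z\in\frac12Z_0$, $\omega\in\frac18\Xi$ and $\eta_n\geq1$. Put $\gamma=\partial_zh$ and $\partial_i=\partial_{\omega_i}$. The curvature condition says that near the closure of $2Z_0\times2\Xi$:
\begin{itemize}
\item[$\mathbf H_1$] the vectors $\gamma,\partial_1\gamma,\dots,\partial_d\gamma$ are linearly independent;
\item[$\mathbf H_2$] if $G$ is a unit vector orthogonal to them, the matrix $(G\cdot\partial_i\partial_j\gamma)$ is nonsingular.
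\end{itemize}
After a rotation of $\eta'$, made before localizing, we may suppose that $G\cdot\partial_1^2\gamma\neq0$ at the origin. Then $\gamma,\partial_1\gamma,\dots,\partial_d\gamma,\partial_1^2\gamma$ form a basis of $\R^{n+1}$ there.

For $\ld\geq1$ let $h_z(\omega)=\ld h(z/\ld,\omega)$. If $z,z'\in\ld Z_0$ and $H=h_z-h_{z'}$, then on $\Xi$
\begin{equation}\label{eq:der}
|\partial^\beta h_z|\lesssim_\beta\ld,\qquad |\partial^\beta H|\lesssim_\beta|z-z'|.
\end{equation}
Moreover $\partial^\beta H=(z-z')\cdot\partial^\beta\gamma(0,0)+O(\e_0|z-z'|)$ for $|\beta|\leq2$. Hence, if $\e_0$ is small, there is $c_0>0$ such that
\begin{equation}\label{eq:cin}
\min_\Xi\,(|H|+|\nabla H|)\leq c_0|z-z'|\quad\Longrightarrow\quad\min_\Xi|\partial_1^2H|\geq c_0|z-z'|.
\end{equation}

\subsection{Reduction to a single frequency}
Fix $a\in C_c^\infty(Z_0)$ equal to $1$ on $\frac12Z_0$. Fix a real smooth function $\chi$, equal to $1$ on $\{\omega\in\frac18\Xi,\ \frac12\leq\eta_n\leq2\}$ and supported in $\{\omega\in\frac14\Xi,\ \frac13\leq\eta_n\leq\frac73\}$. For $k\geq0$ set
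\[
S_kf(z)=2^{-kd/2}a(z)\int e^{i\phi(z,\eta)}\chi(2^{-k}\eta)\widehat f(\eta)\dif\eta .
\]
Expand $b$ in a Fourier series in $z$. The coefficients are symbols in $\eta$ with rapidly decreasing seminorms, and we decompose them dyadically in $\eta_n$. For $p\geq2$, the dyadic pieces $f_k$ of a multiplier of order zero applied to $f$ satisfy $\sum_k\|f_k\|_p^p\lesssim\|f\|_p^p$, by interpolation between $p=2$ and $p=\infty$. Thus Theorem \ref{theo1} follows from the inequality
\begin{equation}\label{eq:sum}
\Bigl\|\sum_{k\geq0}2^{kn/p}S_kf_k\Bigr\|_p\lesssim\Bigl(\sum_{k\geq0}\|f_k\|_p^p\Bigr)^{1/p},\qquad p_n<p<\infty,
\end{equation}
for finite sums. Define
\[
\widehat{K_z}(\eta)=\chi(\eta)e^{-i\eta_nh_z(\omega)},\qquad \mathscr T_\ld f(z)=\langle f,K_z\rangle .
\]
For $\ld=2^k$ we have
\begin{equation}\label{eq:scale}
S_kf(z)=(2\pi)^n\ld^{-d/2}a(z)\,\mathscr T_\ld[f(\cdot/\ld)](\ld z).
\end{equation}
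In the Appendix we deduce \eqref{eq:sum} from the following estimate.

\begin{theoreme}\label{theo2}
For $p_n<p<\infty$ and $\ld\geq1$,
\[
\|\mathscr T_\ld f\|_{L^p(\ld Z_0)}\lesssim\ld^{d(\frac12-\frac1p)}\|f\|_{L^p(\R^n)}.
\]
\end{theoreme}

\subsection{Known estimates}
We use three results from the literature.

\begin{theorem}[{\cite[Theorem 1.4]{GLMX}, \cite[Theorem 1.2]{BHS}}]\label{thm:eps}
Inequality \eqref{eq:main} holds for $p=p_n$ and $\sigma<-\sigma(p_n)$.
\end{theorem}

The $z$-derivatives of $\mathscr T_\ld f$ are given by operators with the same phase and with amplitudes of the same kind. Rescale Theorem \ref{thm:eps}, apply Sobolev's inequality on balls of radius $\e_0/2$, and dualize. For a $1$-separated set $E\subset\ld Z_0$ and $|c_z|\leq1$ this gives
\begin{equation}\label{eq:epsdual}
\Bigl\|\sum_{z\in E}c_zK_z\Bigr\|_{q_n}^{q_n}\lesssim_\e\ld^{d(1-q_n/2)+\e}\,\#E .
\end{equation}

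In the next two statements $\Gamma$ is a smooth map from a cube in $\R^d$ to $\R^{n+1}$ satisfying $\mathbf H_1$ and $\mathbf H_2$. The index $\theta$ runs over the points of $D^{-1/2}\Z^d$ in the cube, and $\widehat{u_\theta}$ is supported in the $O(D^{-1})$-neighborhood of
\[
\{\varsigma\,\Gamma(\omega):\ \tfrac14\leq\varsigma\leq3,\ |\omega-\theta|\lesssim D^{-1/2}\}.
\]
The constants are uniform over the family $\Gamma=\gamma(\bar z,\cdot)$, $\bar z\in Z_0$.

\begin{theorem}[{\cite{BD,BD2}; see \cite[Theorem 2.1]{BHS}}]\label{thm:dec}
For $n\geq2$ and $p=\frac{2(n+1)}{n-1}$,
\[
\Bigl\|\sum_\theta u_\theta\Bigr\|_p^p\lesssim_\e D^{1+\e}\sum_\theta\|u_\theta\|_p^p .
\]
\end{theorem}

Let $n=2$. For each dyadic $s\in[D^{-1/2},1]$, partition the parameter interval into intervals $\tau$ of length comparable to $s$ and at most $s$, with centers $\omega_\tau$. Let $\mathcal V_\tau$ be a tiling of $\R^3$ by translates of
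\[
\{x:\ |x\cdot\Gamma(\omega_\tau)|\leq Ds^2,\ |x\cdot\Gamma'(\omega_\tau)|\leq Ds,\ |x\cdot\Gamma''(\omega_\tau)|\leq D\}.
\]

\begin{theorem}[{\cite[Theorem 1.3]{GWZ}}]\label{thm:env}
For $n=2$,
\[
\Bigl\|\sum_\theta u_\theta\Bigr\|_4^4\lesssim_\e D^\e\sum_s\sum_\tau\sum_{V\in\mathcal V_\tau}|V|^{-1}\Bigl(\int_V\sum_{\theta\in\tau}|u_\theta|^2\Bigr)^2 .
\]
\end{theorem}

In \cite{GWZ} this is stated for the circular cone. For general cones see \cite[Remark 1.7 and Appendix]{GLMX}, and also the appendix of \cite{GM}.

\subsection{Wave packets}
For a function $H$ on $\Xi$, a point $\nu\in\Xi$ and $R\geq1$, put
\[
|H|_{\nu,R}=|H(\nu)|+R^{-1/2}|\nabla H(\nu)| .
\]

\begin{lemma}\label{lem:ibp}
Let $A,R\geq1$. Let $b$ be supported where $\omega\in\Xi$, $|\omega-\nu|\lesssim R^{-1/2}$ and $\frac14\leq\eta_n\leq3$. Suppose that $|\partial_\omega^\beta\partial_{\eta_n}^lb|\lesssim_{\beta,l}R^{|\beta|/2}A^l$ in the coordinates $(\omega,\eta_n)$. Let $H$ be real, with $|\partial^\beta H|\lesssim_\beta AR$ for $|\beta|\geq2$. Then
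\[
\Bigl|\int e^{i\eta_nH(\omega)}b\dif\eta\Bigr|\lesssim_NR^{-d/2}\bigl(1+A^{-1}|H|_{\nu,R}\bigr)^{-N}.
\]
\end{lemma}

\begin{proof}
Substitute $\zeta=(R^{1/2}(\eta'-\eta_n\nu),\eta_n)$, which ranges over a bounded set. The phase becomes $\zeta_nH(\nu)+R^{-1/2}\zeta'\cdot\nabla H(\nu)$ plus a remainder whose derivatives are all $O(A)$. Absorb the remainder in the amplitude, whose derivatives of order $N$ are then $O(A^N)$, and integrate by parts.
\end{proof}

For $y\in\R^n$ let $L_y(\omega)=y'\cdot\omega+y_n$, so that $y\cdot\eta=\eta_nL_y(\omega)$. We use the second dyadic decomposition of \cite{SSS}, that is, a partition of unity in $\omega$ subordinate to a $\ld^{-1/2}$-net $\{\nu\}$ of $\Xi$. Lemma \ref{lem:ibp} gives
\begin{equation}\label{eq:kernel}
|K_z(y)|\lesssim_N\ld^{-d/2}\sum_\nu\bigl(1+|L_y-h_z|_{\nu,\ld}\bigr)^{-N},\qquad\|K_z\|_1\lesssim\ld^{d/2}.
\end{equation}

\begin{lemma}\label{lem:cover}
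Suppose that $|\nabla^2H|\lesssim\ld$ on $\Xi$, that $W,w\geq1$, and that $(w/\ld)^{1/2}\leq s\leq1$. Consider the set of $y\in\R^n$ for which
\[
|(L_y-H)(\nu)|\lesssim Ww,\qquad|\nabla(L_y-H)(\nu)|\lesssim W(w\ld)^{1/2}
\]
at some point $\nu\in\Xi$ of a given ball of radius $O(s)$. This set has measure $O(W^nws^d\ld^d)$.
\end{lemma}

\begin{proof}
By Taylor's formula we may restrict $\nu$ to a $(w/\ld)^{1/2}$-net, at the cost of larger constants. The net has $O(s^d(\ld/w)^{d/2})$ points. Each contributes measure $O(W^nw(w\ld)^{d/2})$.
\end{proof}

We now fix the scales. Let $\kappa=10^{-5}n^{-1}$ and $0<\delta\leq\kappa/(2n)$. Let $D_0<D_1<\cdots$ be powers of two with
\[
D_j^{1+\kappa}\leq D_{j+1}<2D_j^{1+\kappa},\qquad\text{and put}\quad W_j=D_j^\delta .
\]
We always take $D_0$ large in terms of $\delta$ and the operator. In particular $2^j\leq W_j^{1/2}$ for all $j$. Choose smooth functions $0\leq\vartheta_j\leq1$ supported in $[\frac14,3]$ such that $\vartheta_0=1$ on $[\frac13,\frac73]$, $\vartheta_{j+1}=1$ on $\supp\vartheta_j$, and $|\vartheta_j^{(l)}|\lesssim_l2^{jl}$. Choose a real $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_{m\in\Z^d}\psi(\cdot-m)^2=1$.

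A \emph{cube of generation $j$} is a cube $Q\subset\R^{n+1}$ of side $D=D_j$ with a marked point $z_Q\in Q\cap\ld Z_0$. Suppose that $D\leq\ld$. A \emph{packet} of $Q$ is a triple $T=(Q,\theta,k)$ with $\theta\in D^{-1/2}\Z^d\cap\frac12\Xi$ and $k\in\Z^n$. We set
\begin{gather*}
\ell_T(\omega)=k_n+D^{1/2}k'\cdot(\omega-\theta),\qquad h_T=h_{z_Q}+\ell_T,\\
\widehat{\varphi_T}(\eta)=\psi(D^{1/2}(\omega-\theta))\,\vartheta_j(\eta_n)\,e^{-i\eta_nh_T(\omega)},\qquad F[T]=D^{d/2}\langle F,\varphi_T\rangle .
\end{gather*}
In the variable $\zeta=(D^{1/2}(\eta'-\eta_n\theta),\eta_n)$ we have $\eta_n\ell_T=k\cdot\zeta$, and $\widehat{\varphi_T}$ is supported in $(-\pi,\pi)^n$. Parseval's identity and duality give
\begin{equation}\label{eq:bessel}
D^{-d/2}\sum_T|F[T]|^2\leq\|F\|_2^2,\qquad\Bigl\|\sum_Tg_T\varphi_T\Bigr\|_2^2\leq D^{-d/2}\sum_T|g_T|^2,
\end{equation}
where $T$ runs over the packets of $Q$. It is essential that both constants equal $1$. If $\widehat F$ is smooth and supported where $\omega\in\frac13\Xi$ and $\vartheta_j(\eta_n)=1$, then expansion in Fourier series gives
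\begin{equation}\label{eq:expand}
F=\sum_TF[T]\varphi_T,
\end{equation}
with convergence in $L^1$ and $L^2$.

\begin{definition}
Let $D^{-1/2}\leq s\leq1$, let $\omega_0\in\Xi$, and let $\ell$ be an affine function. The corresponding \emph{envelope} $U$ of \emph{aperture} $s$ consists of the packets $T=(Q,\theta,k)$ of $Q$ with
\[
|\theta-\omega_0|\leq s,\qquad|(\ell_T-\ell)(\omega_0)|\leq Ds^2,\qquad|\nabla(\ell_T-\ell)|\leq Ds .
\]
Its \emph{size} is $|U|=Ds^{d+2}$.
\end{definition}

Every packet lies in an envelope of size $D^{-d/2}$.

\begin{lemma}\label{lem:exc}
Every packet satisfies $\|\varphi_T\|_1\lesssim\ld^{d/2}$. For each envelope $U$ of generation $j$ there is a set $\Omega_U\subset\R^n$ such that
\[
|\Omega_U|\lesssim W_j^n\ld^d|U|,\qquad\|\varphi_T\|_{L^1(\R^n\setminus\Omega_U)}\leq\Rap(D_j)\ld^{d/2}\quad(T\in U).
\]
\end{lemma}

\begin{proof}
As in \eqref{eq:kernel},
\[
|\varphi_T(y)|\lesssim_N\ld^{-d/2}\sum_{|\nu-\theta|\lesssim D^{-1/2}}\bigl(1+2^{-j}|L_y-h_T|_{\nu,\ld}\bigr)^{-N}.
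\]
Hence $\|\varphi_T\|_1\lesssim2^{jn}(\ld/D)^{d/2}\leq\ld^{d/2}$. Let $\Omega_U$ be the union of the sets $\{y:|L_y-h_T|_{\nu,\ld}\leq W_j\}$ over $T\in U$ and over the $\nu$ in the sum. Since $2^j\leq W_j^{1/2}$, the bound off $\Omega_U$ follows. For the measure, apply Lemma \ref{lem:cover} with $H=h_{z_Q}+\ell$, $w=Ds^2$ and $W=W_j$, noting that $Ds\leq(w\ld)^{1/2}$.
\end{proof}

\section{A tangency estimate via decoupling}\label{sec3}

The notation of this section is independent of the rest of the paper. Fix $M\geq1$, on which constants may depend. Let $\mu,\nu$ be finitely supported positive measures on $C^3([0,1])$, with total masses $|\mu|,|\nu|$. We call $(\mu,\nu)$ \emph{admissible} if $|f''|,|f'''|\leq M$ for every $f$ in either support, and
\[
g''-f''\geq1\ \text{ on }[0,1]\qquad(f\in\supp\mu,\ g\in\supp\nu).
\]
For $r>0$ and $(t,y,v)\in[0,1]\times\R^2$ let
\[
m_\mu^r(t,y,v)=\mu\{f:\ |f(t)-y|\leq r^2,\ |f'(t)-v|\leq r\}.
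\]
Thus $\int m_\mu^r=4r^3|\mu|$. Put
\[
\fb=\frac1{500},\qquad\fa=\frac{1+\fb}2,\qquad\Lambda_r(\mu,\nu)=r^{-4}\int_{[0,1]\times\R^2}(m_\mu^rm_\nu^r)^{\fa}.
\]

\begin{proposition}\label{pro:tan}
For every admissible pair and $0<r\leq1$,
\[
\Lambda_r(\mu,\nu)\lesssim r^{-1+\frac{11}5\fb}(|\mu||\nu|)^{\fa}.
\]
\end{proposition}

\begin{remark}
What matters is that $11/5>2$. Wolff's tangency bound with exponent $3/2$ \cite{Wolff00} corresponds to the power $\fa=3/4$. Interpolating it with the trivial bound at $\fa=1/2$ would give $2\fb$ in place of $\frac{11}5\fb$, and no saving in Lemma \ref{lem:contested} below.
\end{remark}

Let $\mathbf K(r)$ be the best constant in $\Lambda_r(\mu,\nu)\leq\mathbf K(r)(|\mu||\nu|)^\fa$ for admissible pairs. Let $\mathbf K_0(r)$ be the best constant for admissible pairs supported on polynomials of degree at most two; we call these pairs \emph{quadratic}. Since $m_\mu^r\leq|\mu|$ and $m^r_\nu\leq|\nu|$, the Cauchy--Schwarz inequality gives $\mathbf K_0(r)\leq\mathbf K(r)\leq4/r$. Let $\fe\in[0,1]$ be the infimum of the $e\geq0$ such that $\mathbf K(r)\lesssim r^{-e}$ for $r\leq1$, and define $\fe_0$ from $\mathbf K_0$ in the same way. It suffices to prove
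\begin{equation}\label{eq:exps}
\fe\leq\fe_0\leq1-\tfrac94\fb .
\end{equation}

\subsection{Parabolic rescaling}
Let $1/\rho$ be a positive integer. Partition $[0,1)\times\R^2$ into the \emph{$\rho$-cells}
\[
P=\{(t,y,v):\ 0\leq t-t_0<\rho,\ \ 0\leq y-v(t-t_0)-y_0<\rho^2,\ \ 0\leq v-v_0<\rho\},
\]
where $(t_0,y_0,v_0)\in\rho\Z\times\rho^2\Z\times\rho\Z$. Each has volume $\rho^4$. Let $\mu_P$ be the restriction of $\mu$ to the functions counted by $m_\mu^\rho$ at some point of $P$. Such a function satisfies $f(t_0)=y_0+O(\rho^2)$ and $f'(t_0)=v_0+O(\rho)$. Hence $|\mu_P|\leq m_\mu^{C\rho}$ everywhere on $P$, and
\begin{equation}\label{eq:cells}
\sum_P(|\mu_P||\nu_P|)^\fa\lesssim\Lambda_{C\rho}(\mu,\nu).
\end{equation}

If $r\leq\rho$, then $m_\mu^r=m_{\mu_P}^r$ on $P$. The substitution $\tilde f(t)=\rho^{-2}f(t_0+\rho t)$ preserves admissibility, replaces $r$ by $r/\rho$, and multiplies volumes in $(t,y,v)$ by $\rho^{-4}$. So the contribution of $P$ to $\Lambda_r(\mu,\nu)$ is at most $\Lambda_{r/\rho}(\tilde\mu_P,\tilde\nu_P)$. For quadratic pairs we obtain
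\begin{equation}\label{eq:submult}
\Lambda_r(\mu,\nu)\lesssim\mathbf K_0(r/\rho)\,\Lambda_{C\rho}(\mu,\nu).
\end{equation}
For a general pair take $\rho\approx r^{2/3}$. Then $|\tilde f'''|\leq M\rho\lesssim(r/\rho)^2$. We may therefore replace each $\tilde f$ by its second order Taylor polynomial at $0$, provided we enlarge $r/\rho$ by a constant factor. This gives $\mathbf K(r)\lesssim\mathbf K_0(Cr/\rho)\mathbf K(C\rho)$. Thus $\fe\leq\frac13\fe_0+\frac23\fe$, which is the first inequality in \eqref{eq:exps}.

Identify $x=(x_0,x_1,x_2)\in\R^3$ with the polynomial $x\cdot\Gamma(t)$, where $\Gamma(t)=(1,t,t^2/2)$. We call a quadratic pair \emph{normalized} if both masses are at most $1$ and both supports lie in a fixed large ball of $\R^3$. Apply \eqref{eq:cells} with $\rho=1$, subtract an affine function in each cell, and use homogeneity. We see that $\mathbf K_0(r)$ is at most a constant times the supremum of $\Lambda_r$ over normalized pairs. We treat concentrated and diffuse measures separately.

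\begin{lemma}\label{lem:conc}
Let $(\mu,\nu)$ be normalized, with $\nu$ supported in at most $r^{-5/4}$ cubes of side $r$. Then $\Lambda_r(\mu,\nu)\lesssim r^{-1+1/128}$.
\end{lemma}

\begin{lemma}\label{lem:diff}
Let $(\mu,\nu)$ be normalized, with $\nu(B(x,\rho^2))\lesssim\rho^{5/2}$ for all $x$, where $\rho\leq1$. Then
\[
\Lambda_\rho(\mu,\nu)\lesssim_\e\rho^{-\e}\bigl(\rho^{-1+\frac94\fb}+\rho^{-\frac1{24}(1-3\fb)-\frac{23}{24}\fe_0}\bigr).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pro:tan}]
Let $(\mu,\nu)$ be normalized and let $r$ be small. Write $\nu=\nu_1+\nu_2$, where $\nu_1$ is the restriction of $\nu$ to those cubes of an $r$-grid whose mass exceeds $r^{5/4}$. Since $\fa<1$, we have $\Lambda_r(\mu,\nu)\leq\Lambda_r(\mu,\nu_1)+\Lambda_r(\mu,\nu_2)$. To the first term apply Lemma \ref{lem:conc}. To the second apply \eqref{eq:submult} with $\rho\approx r^{1/2}$, and then Lemma \ref{lem:diff} at the scale $C\rho$. The result is
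\[
\fe_0\leq\max\Bigl\{1-\frac1{128},\ \ \frac{\fe_0}2+\frac12\Bigl(1-\frac94\fb\Bigr),\ \ \frac{47}{48}\fe_0+\frac1{48}(1-3\fb)\Bigr\}.
\]
Since $\frac94\fb<\frac1{128}$, each alternative implies $\fe_0\leq1-\frac94\fb$.
\end{proof}

It remains to prove the two lemmas. In both we may assume that the scale is small.

\subsection{The concentrated case}
\begin{proof}[Proof of Lemma \ref{lem:conc}]
Choose one $g_j\in\supp\nu$ in each cube. Say that $f$ and $g$ \emph{touch at} $t\in[0,1]$ if $|(g-f)(t)|+|(g-f)'(t)|\leq C_1r$, where $C_1$ is a large constant. As $g''-f''\geq1$, a given pair touches only within an interval of length $O(r)$. Let $Y(f)$ be the set of $t$ at which $f$ touches some $g_j$. Put $\tau=r^{1/64}$, and call $f\in\supp\mu$ \emph{rich} if $|Y(f)|\geq\tau$.

We claim that the rich polynomials meet $O(\tau/r)$ cubes of an $r$-grid. If $f$ is rich, cut $Y(f)$ into five consecutive parts of equal measure and consider the first, third and fifth. This shows that there are $\gtrsim(\tau/r)^3$ triples $(j_1,j_2,j_3)$ such that $f$ touches $g_{j_1},g_{j_2},g_{j_3}$ at points $t_1,t_2,t_3$ which are $\tau/5$-separated.

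Fix a triple. Suppose that $f$ and $\tilde f$ both have this property, with points $t_i$ and $\tilde t_i$, and let $\Delta$ be their distance in $\R^3$. Then $|(g_{j_i}-f)'(\tilde t_i)|\lesssim r+\Delta$, whence $|t_i-\tilde t_i|\lesssim r+\Delta$. Expanding $g_{j_i}-\tilde f$ about $\tilde t_i$, we find $|(g_{j_i}-\tilde f)(t_i)|\lesssim r+\Delta^2$. Therefore $|(f-\tilde f)(t_i)|\lesssim r+\Delta^2$ for $i=1,2,3$, and Lagrange interpolation gives
\[
\Delta\lesssim\tau^{-2}(r+\Delta^2).
\]
So either $\Delta\gtrsim\tau^2$ or $\Delta\lesssim\tau^{-2}r$. The polynomials belonging to our triple thus lie in $O(\tau^{-6})$ balls of radius $O(\tau^{-2}r)$, and meet $O(\tau^{-12})$ cubes. There are at most $r^{-15/4}$ triples. The number of cubes containing a rich polynomial is therefore
\[
\lesssim r^{-15/4}\,\tau^{-12}\,(r/\tau)^3=\tau/r,
\]
as claimed.

Write $\mu=\mu'+\mu''$, where $\mu''$ is the restriction to the rich polynomials. If $f$ is counted by $m^r_{\mu'}(t,y,v)$ and $m^r_\nu(t,y,v)>0$, then $t\in Y(f)$. Hence
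\[
\int m^r_{\mu'}\mathbf 1_{\{m^r_\nu>0\}}\lesssim\tau r^3 .
\]
If $g$ is counted by $m^r_\nu(t,y,v)$ and $m^r_{\mu''}(t,y,v)>0$, then $g$ touches at $t$ one of $O(\tau/r)$ fixed rich polynomials, by the claim. Hence
\[
\int m^r_\nu\mathbf 1_{\{m^r_{\mu''}>0\}}\lesssim\tau r^3 .
\]
All these functions are at most $1$, and $\fa\geq1/2$. By the Cauchy--Schwarz inequality,
\[
r^4\Lambda_r(\mu,\nu)\leq\int(m^r_{\mu'}m^r_\nu)^{1/2}+\int(m^r_{\mu''}m^r_\nu)^{1/2}\lesssim\tau^{1/2}r^3 .\qedhere
\]
\end{proof}

\subsection{The diffuse case}
\begin{proof}[Proof of Lemma \ref{lem:diff}]
Let $K=\rho^{-1/12}$. Fix a Schwartz function $\varrho\geq0$ on $\R$, with $\varrho\geq1$ on $[-1,1]$ and $\supp\widehat\varrho\subset[-1,1]$. A dyadic decomposition of $\widehat\varrho$ gives $\varrho=\varrho_{\rm lo}+\sum_\iota\varrho_\iota$. Here $\iota$ takes $O(\log K)$ values $\pm2^{-i}$ with $K^{-1}\lesssim|\iota|\leq1$, and
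\[
|\varrho_{\rm lo}(y)|\lesssim_NK^{-1}(1+|y|/K)^{-N},\qquad\|\varrho_\iota\|_1\lesssim1,\qquad\supp\widehat{\varrho_\iota}\subset\iota\cdot[\tfrac12,2].
\]
Consequently $m_\nu^\rho\leq|H_{\rm lo}|+\sum_\iota|H_\iota|$, where
\[
H_*(t,y,v)=\int\Psi_*(x;t,y,v)\dif\nu(x),\qquad\Psi_*=\varrho_*\Bigl(\frac{x\cdot\Gamma(t)-y}{\rho^2}\Bigr)\varrho\Bigl(\frac{x\cdot\Gamma'(t)-v}\rho\Bigr).
\]

\emph{High frequencies.} We show that
\begin{equation}\label{eq:high}
\|H_\iota\|_{6/5}\lesssim_\e\rho^{3-\frac18-\e}.
\end{equation}
Let $w(x_2)$ be a Schwartz function with compact Fourier support, with $w\geq1$ on the ball containing $\supp\nu$. Partition $[0,1]$ into intervals $J$ of length $K\rho$, the last possibly shorter. For a test function $F$ with $\|F\|_6=1$ put
\[
u_J(x)=w(x_2)\int_{J\times\R^2}F\,\Psi_\iota\dif t\dif y\dif v,\qquad u=\sum_Ju_J .
\]
For fixed $t$, the map $x\mapsto(x\cdot\Gamma(t),x\cdot\Gamma'(t),x_2)$ has Jacobian $1$, and the integral in $(y,v)$ is a convolution with a kernel of $L^1$ norm $O(\rho^3)$. The inequalities of Young, Minkowski and H\"older give
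\[
\|u_J\|_6\lesssim\rho^3(K\rho)^{5/6}\|F\|_{L^6(J\times\R^2)}.
\]
After division by $\iota\rho^{-2}$, each frequency of $u_J$ has the form
\[
\varsigma\bigl(\Gamma(t)+s\Gamma'(t)\bigr)+O(K\rho^2)=\varsigma\,\Gamma(t+s)+O(K^2\rho^2),
\]
with $\frac12\leq\varsigma\leq2$, $t\in J$ and $|s|\lesssim K\rho$. Theorem \ref{thm:dec}, with $n=2$ and $D=(K\rho)^{-2}$, yields $\|u\|_6\lesssim_\e\rho^{3-\e}(K\rho)^{1/2}$. Since $\widehat u$ is supported in a ball of radius $O(\rho^{-2})$, the hypothesis on $\nu$ implies $\int|u|^6\dif\nu\lesssim\rho^{5/2-6}\|u\|_6^6$. Thus
\[
\Bigl|\int FH_\iota\Bigr|\leq\Bigl(\int|u|^6\dif\nu\Bigr)^{1/6}\lesssim_\e\rho^{-\frac7{12}}\rho^{3-\e}(K\rho)^{\frac12}=\rho^{3-\frac18-\e},
\]
which is \eqref{eq:high}. Also $\|H_\iota\|_1\lesssim\rho^3$. Since $\fa+(\fa-6\fb)+5\fb=1$, H\"older's inequality gives
\begin{equation}\label{eq:highpart}
\rho^{-4}\int(m^\rho_\mu|H_\iota|)^\fa\leq\rho^{-4}\|m^\rho_\mu\|_1^\fa\,\|H_\iota\|_1^{\fa-6\fb}\,\|H_\iota\|_{6/5}^{6\fb}\lesssim_\e\rho^{-1+\frac94\fb-\e}.
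\end{equation}

\emph{Low frequencies.} Take $\rho_1\approx K^{1/2}\rho^{1-\e}=\rho^{23/24-\e}$, with $1/\rho_1$ an integer. Then $|H_{\rm lo}|\lesssim K^{-1}\tilde m+\rho^{100}$, where
\[
\tilde m(t,y,v)=\nu\{g:\ |g(t)-y|\leq\rho_1^2,\ |g'(t)-v|\leq\rho^{1-\e}\}.
\]
The term $\rho^{100}$ is harmless, because $m_\mu^\rho$ is supported in a bounded set. If $f$ is counted by $m^\rho_\mu$ and $g$ by $\tilde m$ at the same point, then $|(g-f)'(t)|\leq2\rho^{1-\e}$. This confines $t$ to an interval of length $4\rho^{1-\e}$. Hence, for each $\rho_1$-cell $P$,
\[
\int_Pm_\mu^\rho\,\tilde m\lesssim\rho^{4-\e}|\mu_P||\nu_P| .
\]
By H\"older's inequality on each cell and \eqref{eq:cells},
\begin{align*}
\rho^{-4}\int(K^{-1}m_\mu^\rho\tilde m)^\fa&\lesssim\rho^{-4}\rho_1^{4(1-\fa)}(K^{-1}\rho^{4-\e})^\fa\sum_P(|\mu_P||\nu_P|)^\fa\\
&\lesssim\rho^{-O(\e)}K^{2-3\fa}\,\mathbf K_0(C\rho_1)\lesssim_\e\rho^{-\frac1{24}(1-3\fb)-\frac{23}{24}\fe_0-O(\e)}.
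\end{align*}
Adding \eqref{eq:highpart} over the $O(\log K)$ values of $\iota$ completes the proof.
\end{proof}

\section{The initial scale via wave packet density}\label{sec4}

In this section $D=D_0\leq\ld^{1/2}$, the cube $Q$ has generation $0$, and $E_Q\subset Q\cap\ld Z_0$ is $1$-separated. For a finite set $\bS$ of packets of $Q$ carrying coefficients $g_T$, define the \emph{energy} and the \emph{density} by
\[
\En(\bS)=D^{-d/2}\sum_{T\in\bS}|g_T|^2,\qquad\Den(\bS)^2=\sup_U\frac{\En(\bS\cap U)}{|U|},
\]
where $U$ runs over all envelopes. Note that $|g_T|\leq\Den(\bS)$ for $T\in\bS$. The next lemma is a density estimate in the sense of \cite{GHLW}. The approximation by a translation invariant operator follows \cite{BHS}.

\begin{lemma}\label{lem:den}
We have
\[
\sum_{z\in E_Q}\Bigl|\sum_{T\in\bS}g_T\langle\varphi_T,K_z\rangle\Bigr|^{p_n}\lesssim_\e D^\e\,\Den(\bS)^{p_n-2}\En(\bS).
\]
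\end{lemma}

\begin{proof}
Put $x=z-z_Q$ and $\Gamma=\gamma(z_Q/\ld,\cdot)$. Then $h_z-h_{z_Q}=x\cdot\Gamma(\omega)+\mathcal R(x,\omega)$. Since $D^2\leq\ld$, all derivatives of $\mathcal R$ with respect to $(x/D,\omega)$ are bounded for $|x|\lesssim D$. Multiply $\chi(\eta)e^{i\eta_n\mathcal R}$ by a cutoff in $x/D$ and expand it in a Fourier series in $x/D$. The coefficients decrease rapidly in every $C^N$ norm in $\eta$. It is therefore enough to prove the bound with $\langle\varphi_T,K_z\rangle$ replaced by
\[
u_T(x)=w(x/D)\int e^{i\eta_n(x\cdot\Gamma(\omega)-\ell_T(\omega))}\psi(D^{1/2}(\omega-\theta))\,\tilde\chi(\eta)\dif\eta .
\]
Here $\tilde\chi$ has bounded derivatives and is supported in $\supp\chi$. The function $w$ is Schwartz, has compact Fourier support, and is at least $1$ on $[-1,1]^{n+1}$.

Let $u_\theta$ be the sum of $g_Tu_T$ over the $T\in\bS$ with direction $\theta$, and let $u=\sum_\theta u_\theta$. The $u_\theta$ have the Fourier supports required in Theorems \ref{thm:dec} and \ref{thm:env}. As $\widehat u$ has bounded support, $\sum_{z\in E_Q}|u(z-z_Q)|^{p_n}\lesssim\|u\|_{p_n}^{p_n}$.

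Lemma \ref{lem:ibp}, with $R=D$ and $A=1+|x|/D$, gives $|u_T|\lesssim_ND^{-d/2}w_T$, where
\[
w_T(x)=(1+|x|/D)^{-N}\bigl(1+|x\cdot\Gamma-\ell_T|_{\theta,D}\bigr)^{-N}.
\]
For fixed $\theta$ we have $\sum_kw_T\lesssim1$, and $\mathbf H_1$ gives $\int w_T\lesssim D^{1+d/2}$. Hence, for $1\leq p<\infty$,
\begin{equation}\label{eq:utheta}
|u_\theta|^p\lesssim D^{-dp/2}\sum_k|g_T|^pw_T,\qquad\sum_\theta\|u_\theta\|_p^p\lesssim D^{1+d/2-dp/2}\sum_{T\in\bS}|g_T|^p .
\end{equation}
If $n\geq3$, then $dp_n/2=d+2$. Theorem \ref{thm:dec} gives $\|u\|_{p_n}^{p_n}\lesssim_\e D^{\e-d/2}\sum|g_T|^{p_n}$, which suffices.

Let $n=2$. By \eqref{eq:utheta}, $\sum_\theta\|u_\theta\|_2^2\lesssim D\,\En(\bS)$. In view of Theorem \ref{thm:env}, it is enough to show that for each $s$, $\tau$ and $V\in\mathcal V_\tau$,
\begin{equation}\label{eq:avg}
|V|^{-1}\int_V\sum_{\theta\in\tau}|u_\theta|^2\lesssim_\e D^{-1+2\e}\Den(\bS)^2 .
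\end{equation}
Use the first part of \eqref{eq:utheta} with $p=2$ and $N$ large. At any point $x$, the terms with $|x|>D^{1+\e}$ or $|x\cdot\Gamma-\ell_T|_{\theta,D}>D^\e$ contribute $O(D^{-1}\max|g_T|^2)$ in total. For the other terms, Taylor's formula gives
\[
|(x\cdot\Gamma-\ell_T)(\omega_\tau)|\lesssim D^{1+\e}s^2,\qquad|(x\cdot\Gamma-\ell_T)'(\omega_\tau)|\lesssim D^{1+\e}s .
\]
If $x\in V$, we may replace $x$ here by the center of $V$. So these packets lie in $O(D^{2\e})$ envelopes of aperture $s$, and the sum of their $|g_T|^2$ is $O(D^{3/2+2\e}s^3\Den(\bS)^2)$. Since $\int w_T\lesssim D^{3/2}$ and $|V|\approx D^3s^3$, we obtain \eqref{eq:avg}.
\end{proof}

\begin{proposition}\label{pro:base}
Let $F_Q=\sum_{z\in E_Q}c_zK_z$ with $|c_z|\leq1$, let $g_T=F_Q[T]$, and let $\alpha>0$. Every finite set $\bS$ of packets of $Q$ has a subset $\bS_0$ such that
\[
\En(\bS_0)\lesssim W_0\,\alpha^{2-q_n}\#E_Q,
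\]
and such that $\bS\setminus\bS_0$ is covered by envelopes of total size $O(W_0\,\alpha^{-q_n}\#E_Q)$.
\end{proposition}

\begin{proof}
For any $\bS'\subset\bS$, H\"older's inequality and Lemma \ref{lem:den} with $\e=\delta$ give
\[
\En(\bS')=\sum_{z\in E_Q}\overline{c_z}\sum_{T\in\bS'}g_T\langle\varphi_T,K_z\rangle\lesssim(\#E_Q)^{1/q_n}\bigl(W_0\Den(\bS')^{p_n-2}\En(\bS')\bigr)^{1/p_n}.
\]
Since $(p_n-2)/(p_n-1)=2-q_n$, it follows that
\begin{equation}\label{eq:self}
\En(\bS')\lesssim W_0\,\Den(\bS')^{2-q_n}\#E_Q .
\end{equation}

Choose $I\geq0$ with $\Den(\bS)\leq2^I\alpha$, and put $\bS_I=\bS$. For $i=I-1,\dots,0$ we obtain $\bS_i$ from $\bS_{i+1}$ as follows. As long as the remaining packets of some envelope $U$ have energy greater than $(2^i\alpha)^2|U|$, select such a $U$ and delete its packets. The process stops, and leaves a set $\bS_i$ with $\Den(\bS_i)\leq2^i\alpha$. By \eqref{eq:self}, the envelopes selected at this step have total size at most
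\[
(2^i\alpha)^{-2}\En(\bS_{i+1})\lesssim W_0(2^i\alpha)^{-q_n}\#E_Q .
\]
Sum over $i\geq0$, and apply \eqref{eq:self} to $\bS_0$.
\end{proof}

\section{The endpoint estimate via iteration over scales}\label{sec5}

Theorem \ref{theo2} is a consequence of the following level set estimate.

\begin{proposition}\label{pro:weak}
Let $1<q<q_n$, let $E\subset\ld Z_0$ be $1$-separated, and let $F=\sum_{z\in E}c_zK_z$ with $|c_z|\leq1$. Then for all $\alpha>0$,
\begin{equation}\label{eq:weak}
|\{|F|>\alpha\ld^{-d/2}\}|\lesssim\alpha^{-q}\ld^d\,\#E .
\end{equation}
\end{proposition}

Indeed, fix $\bar z\in[0,1)^{n+1}$ and consider sequences on $(\bar z+\Z^{n+1})\cap\ld Z_0$. By \eqref{eq:weak}, the map $(c_z)\mapsto\ld^{d/2}\sum c_zK_z$ is of restricted weak type $(q,q)$, with target measure $\ld^{-d}\dif y$, for every $1<q<q_n$. By real interpolation it is of strong type in the same range, uniformly in $\ld$ and $\bar z$. Dualizing and integrating in $\bar z$ gives Theorem \ref{theo2}.

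The rest of this section proves Proposition \ref{pro:weak}.

\subsection{Choice of the cubes}
Fix $\delta\leq\kappa/(2n)$ with $4(n+1)\delta/\kappa\leq q_n-q$. For bounded $\alpha$, \eqref{eq:weak} follows from the $L^1$ bound in \eqref{eq:kernel}. For $\alpha\geq\ld^{\kappa/10}$ it follows from \eqref{eq:epsdual}. So we assume that $\alpha$ is large and $\alpha<\ld^{\kappa/10}$. Let $D_0$ be the power of two in $[\alpha^{4/\kappa},2\alpha^{4/\kappa})$. Then $D_0$ is large, $D_0\leq\ld^{1/2}$, and
\begin{equation}\label{eq:params}
W_0^{n+1}\lesssim\alpha^{q_n-q},\qquad\sum_{j\geq0}W_j^nD_j^{-\kappa}\lesssim D_0^{-\kappa/2}\leq\alpha^{-2}.
\end{equation}
Define $J$ by $D_J\leq\ld<D_{J+1}$.

For $0\leq j\leq J+1$ consider the nested grids of side $D_j$, all translated by the same uniformly random vector in $[0,D_{J+1})^{n+1}$. A given point lies within $D_j^{1-\kappa}$ of the boundary of its $D_j$-cube with probability $O(D_j^{-\kappa})$. So, for some translation, at most $O(D_0^{-\kappa}\#E)$ points of $E$ do this for some $j\leq J$. By \eqref{eq:kernel} they contribute $O(\alpha^{-4}\ld^{d/2}\#E)$ to $\|F\|_1$. This is acceptable in \eqref{eq:weak}, and we remove them from $E$.

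Let $\mathcal Q_j$ be the family of $D_j$-cubes which meet $E$. For each of them put $E_Q=E\cap Q$ and mark a point $z_Q\in E_Q$. Distinct cubes of $\mathcal Q_j$ inside the same cube of $\mathcal Q_{j+1}$ are called \emph{siblings}. If $Q,Q'$ are siblings, then
\begin{equation}\label{eq:sep}
D_j^{1-\kappa}\leq|z-z'|\lesssim D_j^{1+\kappa}\qquad(z\in E_Q,\ z'\in E_{Q'}).
\end{equation}

\begin{definition}
Let $Q\in\mathcal Q_j$ with $j\leq J$, and let $T=(Q,\theta,k)$.
\begin{itemize}
\item $Q$ is \emph{light} if $\#E_Q\leq D_j^{1+\kappa}$, and \emph{heavy} otherwise.
\item $T$ is \emph{attached} to $z\in E_Q$ if $|h_T-h_z|_{\theta,D_j}\leq W_j$. It is \emph{attached} if there is such a $z$.
\item $T$ is \emph{contested} if $Q$ is light, $T$ is attached, and $|h_T-h_{z'}|_{\theta,D_j}\leq D_j^{2\kappa}$ for some point $z'\in E$ in a light sibling of $Q$.
\end{itemize}
\end{definition}

A cube of $\mathcal Q_j$ has at most $D_j^{O(1)}$ attached packets. If $T$ is attached to $z$, then $|\nabla^2(h_T-h_z)|\lesssim D_j$ by \eqref{eq:der}, and therefore
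\begin{equation}\label{eq:att}
|h_T-h_z|_{\nu,R}\lesssim W_j\qquad\text{whenever }|\nu-\theta|\lesssim D_j^{-1/2},\ R\geq D_j .
\end{equation}

\subsection{Counting the contested packets}
\begin{lemma}\label{lem:contested}
The number of contested packets of generation $j$ is $O(D_j^{d/2-\kappa}\#E)$.
\end{lemma}

\begin{proof}
Write $D=D_j$ and fix light siblings $Q,Q'$. Partition each of $E_Q$ and $E_{Q'}$ into $O(D^{(n+1)\kappa})$ sets of diameter at most $cD^{1-\kappa}$, where $c$ is a small constant. Fix two of these sets, $A\subset E_Q$ and $B\subset E_{Q'}$. Let $\mathbb X$ be the set of packets $T$ of $Q$ such that $|h_T-h_z|_{\theta,D}\leq D^{2\kappa}$ for some $z\in A$ and also for some $z\in B$. We shall prove
\begin{equation}\label{eq:X}
\#\mathbb X\lesssim D^{\frac d2-\frac{\fb}{10}+(2n+15)\kappa}(\#E_Q+\#E_{Q'}).
\end{equation}
Each cube has $O(D^{(n+1)\kappa})$ siblings, so summing over $A,B,Q,Q'$ gives the bound $D^{d/2-\fb/10+(5n+18)\kappa}\#E$. Since $(5n+19)\kappa\leq\fb/10$, the lemma follows.

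We may assume that $\mathbb X$ is nonempty. Then there are $z_0\in A$ and $z_1\in B$ such that $h_{z_1}-h_{z_0}$ and its gradient are $O(D^{1/2+2\kappa})$ at some point. Put $L=|z_1-z_0|$. By \eqref{eq:sep} and \eqref{eq:cin}, $\pm\partial_1^2(h_{z_1}-h_{z_0})\geq c_0L$ on $\Xi$ for one choice of sign, which we keep.

Fix $\theta''=(\theta_2,\dots,\theta_d)$. There are $O(D^{(d-1)/2})$ choices, and nothing to choose if $n=2$. For $0\leq t\leq1$ let
\[
\omega(t)=(\e_0(2t-1),\theta''),\qquad f_z(t)=\pm\frac{C_2}L(h_z-h_{z_0})(\omega(t)),\qquad C_2=\frac3{4\e_0^2c_0}.
\]
Then $f_{z_0}=0$ and $f_{z_1}''\geq3$. If $c$ is small, \eqref{eq:der} gives $f_z''\leq1$ for $z\in A$ and $f_z''\geq2$ for $z\in B$. So $\mu=\sum_{z\in A}\delta_{f_z}$ and $\nu=\sum_{z\in B}\delta_{f_z}$ form an admissible pair, with $M=O(1)$.

The restriction of $h_T$ to the line $\omega(t)$ depends only on $\pi=(\theta_1,k_1,k_n)$. Let $n_A(\pi)$ be the number of $z\in A$ with
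\[
|(h_T-h_z)(\theta)|\leq D^{2\kappa},\qquad|\partial_1(h_T-h_z)(\theta)|\leq D^{1/2+2\kappa},
\]
and define $n_B(\pi)$ in the same way. For a given $z$, the condition $|h_T-h_z|_{\theta,D}\leq D^{2\kappa}$ leaves $O(D^{2\kappa(d-1)})$ choices of $(k_2,\dots,k_d)$. The number of $T\in\mathbb X$ with the given $\theta''$ and $\pi$ is therefore
\begin{equation}\label{eq:fibre}
\lesssim D^{2\kappa(d-1)}\min\{n_A(\pi),n_B(\pi)\}\leq D^{2\kappa(d-1)}\bigl(n_A(\pi)n_B(\pi)\bigr)^\fa .
\end{equation}
The last step uses that $n_A,n_B$ are integers and $\fa\geq1/2$.

Let $f_\pi$ be defined like $f_z$, with $h_T$ in place of $h_z$. Consider the sets
\[
\Bigl\{(t,y,v):\ |\omega_1(t)-\theta_1|<\frac{D^{-1/2}}2,\ \ |y-f_\pi(t)|<\frac{C_2}{2L},\ \ |v-f_\pi'(t)|<\frac{\e_0C_2D^{1/2}}L\Bigr\}.
\]
They have volume $\approx L^{-2}$. They are disjoint for distinct $\pi$, since $t$ determines $\theta_1$, then $v$ determines $k_1$, and then $y$ determines $k_n$. Suppose that $z$ is counted by $n_A(\pi)$ or $n_B(\pi)$. As $|\partial_1^2(h_T-h_z)|\lesssim D^{1+\kappa}$ and $L\geq D^{1-\kappa}$, on the set belonging to $\pi$ we have
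\[
|f_z(t)-y|\lesssim D^{-1+3\kappa},\qquad|f_z'(t)-v|\lesssim D^{-1/2+3\kappa}.
\]
With $r=D^{-1/2+4\kappa}$ it follows that $m_\mu^r\geq n_A(\pi)$ and $m_\nu^r\geq n_B(\pi)$ there. By Proposition \ref{pro:tan},
\begin{align*}
\sum_\pi\bigl(n_A(\pi)n_B(\pi)\bigr)^\fa\lesssim L^2r^4\Lambda_r(\mu,\nu)&\lesssim D^{18\kappa}D^{\frac12-\frac{11}{10}\fb}(\#E_Q+\#E_{Q'})^{1+\fb}\\
&\lesssim D^{\frac12-\frac{\fb}{10}+19\kappa}(\#E_Q+\#E_{Q'}),
\end{align*}
because both cubes are light. Combining this with \eqref{eq:fibre} and summing over $\theta''$ proves \eqref{eq:X}.
\end{proof}

\subsection{The iteration}
For $0\leq j\leq J$ and $Q\in\mathcal Q_j$ we construct a set $\TT_Q$ of attached packets of $Q$, with nonzero coefficients $g_T$, such that
\begin{equation}\label{eq:ind}
\En(\TT_Q):=D_j^{-d/2}\sum_{T\in\TT_Q}|g_T|^2\leq B_j\,\#E_Q .
\end{equation}
Here
\[
B_0=CW_0\alpha^{2-q_n},\qquad B_{j+1}=(1+D_j^{-1})B_j,
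\]
so that $B_j\leq2B_0\leq D_0$ for all $j$. In particular, \eqref{eq:ind} implies $\sum_{T\in\TT_Q}|g_T|\leq D_j^{O(1)}$.

Along the way we select envelopes, and $\Omega$ denotes the union of the sets $\Omega_U$ of Lemma \ref{lem:exc} over all selected $U$. We call a function \emph{$j$-negligible} if its norm in $L^1(\R^n\setminus\Omega)$ is at most $\Rap(D_j)\ld^{d/2}\#E$. Since $\#\mathcal Q_j\leq\#E$, an error of $\Rap(D_j)\ld^{d/2}$ for each cube is $j$-negligible.

\smallskip
\emph{Step 1: generation $0$.} For $Q\in\mathcal Q_0$ expand $F_Q=\sum_{z\in E_Q}c_zK_z$ by \eqref{eq:expand}. Lemma \ref{lem:ibp} gives
\[
|K_z[T]|\lesssim_N\bigl(1+|h_T-h_z|_{\theta,D_0}\bigr)^{-N}.
\]
So all coefficients of $F_Q$ are at most $D_0^{O(1)}$, and those of the unattached packets have absolute sum $\Rap(D_0)$. Apply Proposition \ref{pro:base} to the attached packets with nonzero coefficients. Put $\TT_Q=\bS_0$, and select the envelopes which that proposition provides. Then \eqref{eq:ind} holds for $j=0$, and the selected envelopes have total size $O(W_0\alpha^{-q_n}\#E)$. By Lemma \ref{lem:exc}, the function $F-\sum_{Q\in\mathcal Q_0}\sum_{T\in\TT_Q}g_T\varphi_T$ is $0$-negligible.

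\smallskip
\emph{Step 2: pruning.} Suppose that generation $j\leq J$ has been constructed. Let $\TT_Q'$ be empty if $Q$ is heavy. If $Q$ is light, let $\TT_Q'$ be the set of uncontested packets in $\TT_Q$.

An attached packet satisfies $|\ell_T(0)|+|\nabla\ell_T|\lesssim D_j$. So the attached packets of a heavy cube lie in $O(1)$ envelopes of aperture $1$, each of size $D_j$. There are at most $D_j^{-1-\kappa}\#E$ heavy cubes. Each contested packet lies in an envelope of size $D_j^{-d/2}$. Select all these envelopes. By Lemma \ref{lem:contested} their total size is $O(D_j^{-\kappa}\#E)$. By Lemma \ref{lem:exc}, the sum of the deleted terms $g_T\varphi_T$ is $j$-negligible.

\smallskip
\emph{Step 3: orthogonality.} For $P\in\mathcal Q_{j+1}$ let
\[
G_P=\sum_{Q\in\mathcal Q_j,\ Q\subset P}\ \sum_{T\in\TT_Q'}g_T\varphi_T .
\]
Let $T\in\TT_Q'$ and $T'\in\TT'_{Q'}$, where $Q,Q'$ are siblings; both are necessarily light. Suppose that the Fourier supports of $\varphi_T$ and $\varphi_{T'}$ meet, and let $T'$ be attached to $z'$. Since $T=(Q,\theta,k)$ is uncontested, \eqref{eq:att} gives
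\[
|h_T-h_{T'}|_{\theta,D_j}\geq|h_T-h_{z'}|_{\theta,D_j}-CW_j\geq\tfrac12D_j^{2\kappa}.
\]
The derivatives of $h_T-h_{T'}$ of order at least two are $O(D_j^{1+\kappa})$. Lemma \ref{lem:ibp}, with $R=D_j$ and $A=D_j^\kappa$, shows that $\langle\varphi_T,\varphi_{T'}\rangle=\Rap(D_j)$. Only $D_j^{O(1)}$ packets occur in $G_P$. We use \eqref{eq:bessel} within each $Q$ and the Cauchy--Schwarz inequality for the cross terms. As $D_0$ is large, this yields
\begin{equation}\label{eq:orth}
\|G_P\|_2^2\leq(1+D_j^{-1})\sum_{Q\subset P}\En(\TT_Q)\leq B_{j+1}\#E_P .
\end{equation}

\smallskip
\emph{Step 4: the next generation.} If $j<J$, expand $G_P$ in the packets of $P$. Formula \eqref{eq:expand} applies. Indeed $\vartheta_{j+1}=1$ on $\supp\vartheta_j$, and generation $i$ enlarges the support in $\omega$ by at most $2D_i^{-1/2}$ in each coordinate, so that this support stays in $\frac13\Xi$. Let $\TT_P$ consist of the attached packets $\tilde T$ of $P$ for which $g_{\tilde T}=G_P[\tilde T]$ is nonzero. By \eqref{eq:bessel} and \eqref{eq:orth}, inequality \eqref{eq:ind} holds for $j+1$.

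It remains to estimate the unattached packets $\tilde T=(P,\tilde\theta,\tilde k)$. Let $T$ occur in $G_P$ and be attached to $z$, and suppose that the Fourier supports of $\varphi_T$ and $\varphi_{\tilde T}$ meet. By \eqref{eq:att},
\[
|h_{\tilde T}-h_T|_{\tilde\theta,D_{j+1}}\geq|h_{\tilde T}-h_z|_{\tilde\theta,D_{j+1}}-CW_j\geq\tfrac12W_{j+1}.
\]
Apply Lemma \ref{lem:ibp} with $R=D_{j+1}$ and $A=2^{j+1}\leq W_{j+1}^{1/2}$, and sum over $\tilde k$ and $\tilde\theta$. The sum of $|\varphi_T[\tilde T]|$ over the unattached $\tilde T$ is $\Rap(D_{j+1})$. The same then holds for $G_P$ in place of $\varphi_T$. So the terms omitted in this step form a $(j+1)$-negligible function.

\smallskip
\emph{Step 5: conclusion.} We stop after Step 3 with $j=J$, and put $G=\sum_{P\in\mathcal Q_{J+1}}G_P$. As $D_{J+1}>\ld$, this sum has at most $2^{n+1}$ terms. By \eqref{eq:orth}, Lemma \ref{lem:exc} and \eqref{eq:params},
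\begin{align*}
\|G\|_2^2&\lesssim W_0\alpha^{2-q_n}\#E\lesssim\alpha^{2-q}\#E,\\
|\Omega|&\lesssim\Bigl(W_0^{n+1}\alpha^{-q_n}+\sum_jW_j^nD_j^{-\kappa}\Bigr)\ld^d\#E\lesssim\alpha^{-q}\ld^d\#E,\\
\|F-G\|_{L^1(\R^n\setminus\Omega)}&\lesssim\sum_jD_j^{-1}\ld^{d/2}\#E\lesssim\alpha^{-1}\ld^{d/2}\#E .
\end{align*}
Chebyshev's inequality now gives
\[
|\{|F|>\alpha\ld^{-d/2}\}|\leq|\Omega|+\frac{4\ld^d}{\alpha^2}\|G\|_2^2+\frac{2\ld^{d/2}}\alpha\|F-G\|_{L^1(\R^n\setminus\Omega)}\lesssim\alpha^{-q}\ld^d\#E .
\]
This proves Proposition \ref{pro:weak}, and with it Theorem \ref{theo2}.\qed

\section{Appendix}

We deduce \eqref{eq:sum} from Theorem \ref{theo2}. The method is that of \cite{PRS}; see also \cite{LS}.

Fix $p_n<r<p<\infty$. By Theorem \ref{theo2} and \eqref{eq:scale},
\begin{equation}\label{eq:Sk}
\|S_kg\|_r\lesssim2^{-kn/r}\|g\|_r,\qquad\|2^{-k}\nabla S_kg\|_p\lesssim2^{-kn/p}\|g\|_p .
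\end{equation}
For the second bound, separate the variables in the differentiated amplitude by a Fourier series, as in Section \ref{sec2}.

Let $B$ be a dyadic cube of side $2^{m-k}$, with $m\geq0$. We claim that, with $c=\min\{1,n/r\}$,
\begin{equation}\label{eq:bmo}
\frac1{|B|}\int_B|S_kg|\lesssim2^{-cm}\|g\|_\infty .
\end{equation}
Suppose first that $m\leq k$. We may assume that there is a point $z_B\in B\cap Z_0$. Let $\ld=2^k$, and consider the union of the sets $\{y:|L_y-h_{\ld z}|_{\nu,\ld}\leq2^{m/2}\}$ over all $\nu$ and all $z\in B\cap Z_0$. Apply Lemma \ref{lem:cover} with $H=h_{\ld z_B}$, $w=2^m$ and $W=s=1$. In view of \eqref{eq:der}, the union has measure $O(2^m\ld^d)$. Its dilate $X$ by the factor $\ld^{-1}$ thus has measure $O(2^{m-k})$. By \eqref{eq:kernel} and \eqref{eq:scale}, $|S_k(g\mathbf 1_{\R^n\setminus X})|\lesssim2^{-m}\|g\|_\infty$ on $B$. By H\"older's inequality and \eqref{eq:Sk},
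\[
\frac1{|B|}\int_B|S_k(g\mathbf 1_X)|\lesssim|B|^{-1/r}2^{-kn/r}|X|^{1/r}\|g\|_\infty\lesssim2^{-mn/r}\|g\|_\infty .
\]
This proves \eqref{eq:bmo} for $m\leq k$. If $m>k$, apply the case $m=k$ to the $O(1)$ unit cubes which meet $Z_0$. The average over $B$ is then $O(2^{-(n+1)(m-k)}2^{-ck}\|g\|_\infty)$, which suffices.

Let $B_l(z)$ be the dyadic cube of side $2^{-l}$ containing $z$. For a sequence $\mathbf g=(g_k)$ and $m\geq0$ define
\[
\mathcal M_m\mathbf g(z)=\sup_k\frac1{|B_{k-m}(z)|}\int_{B_{k-m}(z)}|S_kg_k| .
\]
By \eqref{eq:Sk} and \eqref{eq:bmo},
\[
\|\mathcal M_m\mathbf g\|_r^r\leq\sum_k\|S_kg_k\|_r^r\lesssim\sum_k2^{-kn}\|g_k\|_r^r,\qquad\|\mathcal M_m\mathbf g\|_\infty\lesssim2^{-cm}\sup_k\|g_k\|_\infty .
\]
The Marcinkiewicz interpolation theorem gives
\begin{equation}\label{eq:Mm}
\|\mathcal M_m\mathbf g\|_p\lesssim2^{-c(1-r/p)m}\Bigl(\sum_k2^{-kn}\|g_k\|_p^p\Bigr)^{1/p}.
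\end{equation}

Now take $g_k=2^{kn/p}f_k$ and $u=\sum_kS_kg_k$, and write $\osc_B$ for the mean oscillation over $B$. The dyadic sharp function of $u$ satisfies
\[
u^\#(z)\leq\sum_{m\in\Z}\sup_k\ \osc_{B_{k-m}(z)}(S_kg_k).
\]
A term with $m\geq0$ is at most $2\mathcal M_m\mathbf g$ and is controlled by \eqref{eq:Mm}. By Poincar\'e's inequality and \eqref{eq:Sk}, a term with $m<0$ has $L^p$ norm
\[
\lesssim2^m\Bigl(\sum_k\|2^{-k}\nabla S_kg_k\|_p^p\Bigr)^{1/p}\lesssim2^m\Bigl(\sum_k\|f_k\|_p^p\Bigr)^{1/p}.
\]
Summing in $m$ and using the Fefferman--Stein inequality $\|u\|_p\lesssim\|u^\#\|_p$, we obtain \eqref{eq:sum}. Theorem \ref{theo1} is proved.\qed

\end{document}
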